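# Feedback Vertex Set and Rooted Leaf Out-Branching have no linear-vertex kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unless coNP ⊆ NP/poly, undirected Feedback Vertex Set has no kernel with $O(k)$ vertices. More precisely, its optimal compression length is $\Theta(k^2\log k)$ bits, and a kernel that does not increase the parameter cannot have $O(k^{9/8-\varepsilon})$ vertices. We prove the same tight compression bound for Rooted $k$-Leaf Out-Branching, which answers the linear-kernel question of Daligault and Thomassé in the negative. The proofs use a lower-bound criterion that is sensitive to logarithmic and even constant factors.

## 1. Introduction

We study two problems parameterized by $k$.

* **Feedback Vertex Set (FVS).** Can at most $k$ vertices be deleted from an undirected graph to leave a forest?
* **Rooted Leaf Out-Branching (LOB).** Does a digraph have a spanning out-tree with a given root and at least $k$ leaves?

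A *kernel* is a deterministic polynomial-time map to an equivalent instance of the same problem, of size bounded in terms of $k$. It is *proper* if the new parameter satisfies $k'\le k$. A *compression of length* $g(k)$ is a deterministic polynomial-time map to strings of at most $g(k)$ bits that never gives a yes-instance and a no-instance the same image. Logarithms are binary, and $[q]=\{1,\dots,q\}$.

### Previous results

Thomassé [15] gave a kernel for FVS with $O(k^2)$ vertices and edges. Iwata [10] improved it to $2k^2+k$ vertices and $4k^2$ edges. Dell and van Melkebeek [7] excluded compressions of length $O(k^{2-\varepsilon})$ unless coNP ⊆ NP/poly.

A graph with $O(k)$ vertices can hold $\Theta(k^2)$ bits, so that lower bound leaves open the long-standing question of a linear-vertex kernel. To my knowledge, no superlinear lower bound on the number of vertices was known. The recent lower bounds for *directed* FVS [17] concern a different problem.

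For LOB, Daligault and Thomassé [6] gave a kernel with $O(k^2)$ vertices and arcs and asked whether a linear kernel exists. Linear-vertex kernels are known for acyclic digraphs [5] and for $H$-minor-free digraphs [3]. The authors of [3] repeat the question for general digraphs.

### New results

**Theorem 1.** Unless coNP ⊆ NP/poly, there is no $\varepsilon>0$ for which FVS has a compression of length $(\frac14-\varepsilon)k^2\log k$ for all large $k$.

**Theorem 2.** Let $\kappa\ge1$ and $0<\delta<1/(8\kappa^2)$. Unless coNP ⊆ NP/poly, FVS has no kernel with $k'\le\kappa k$ and $O(k^{1+\delta})$ vertices. In particular, it has no proper kernel with $O(k^{9/8-\varepsilon})$ vertices.

**Theorem 3.** There is a $\gamma>0$ such that, unless coNP ⊆ NP/poly, LOB has no compression of length $\gamma k^2\log k$ for all large $k$.

The known kernels take $O(k^2\log k)$ bits, so Theorems 1 and 3 are tight up to a constant factor.

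**Corollary 4.** Unless coNP ⊆ NP/poly, neither problem has a kernel with $o(k\sqrt{\log k})$ vertices, or a kernel with $o(k^2)$ edges. This holds even if the kernel may increase the parameter.

*Proof.* In a $v$-vertex instance we may cap edge multiplicities at two and the parameter at $v+1$. The instance then takes $O(v^2)$ bits. An instance with $e\ge2$ edges takes $O(e\log e)$ bits, since isolated vertices can be dropped for FVS and force a negative answer for LOB. Either kernel would therefore give a compression of length $o(k^2\log k)$. ∎

### Method and credit

Our gadgets resemble a step in the approach of Kowalik and Mucha [11] to linear kernels. They treat leaves as a nonseparating set and identify separators of degree-two vertices as the obstruction to having many leaves. They remove this obstruction by an exchange argument, which moves the omitted vertex along a cycle at no cost.

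We use a similar freedom to prove lower bounds. A long cycle or path contributes only a constant to the parameter, and the position of its omitted vertices is free. We attach $\Theta(k)$ shared vertices to each of $\Theta(k)$ such threads. Each attachment position stores $\Theta(\log k)$ bits. Moving the omitted vertices makes every thread harmless except those being read. For LOB, the threads are the bidirected paths that [6] identified as the difficulty.

Section 2 shows that information stored in this way cannot be compressed. It prunes candidates using collisions, in the spirit of Fortune [9] and Fortnow and Santhanam [8]. It then combines isolation with Reed–Solomon decoding, as Sivakumar [13] did for membership-comparable sets.

## 2. Tables cannot be compressed

Fix an integer $m$. Let $q=2^\ell$, and identify $[q]$ with $\{0,1\}^\ell$. A *$q$-formula* is a CNF formula with at most $q$ variables and at most $q$ clauses, each having one to three literals. It has $m\ell$ distinguished variables, which we read as a tuple $z=(z_1,\dots,z_m)\in[q]^m$.

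For a $q$-formula $\psi$ and a set $A\subseteq[q]^m$, call $(\psi,A)$ *positive* if $\psi$ has a satisfying assignment with $z\in A$.

**Lemma 5.** Fix integers $c,d\ge1$ and $m\ge d+2$, and put $t=cq^d$. Suppose a deterministic algorithm does the following for all sufficiently large $q=2^\ell$. It maps every pair $(\psi,A)$ with $|A|=t$, in time $q^{O(1)}$, to a string $f(\psi,A)$ of length at most
$$(m-d-1)\,t\,\ell ,$$
and it never gives a positive and a non-positive pair the same image. Then coNP ⊆ NP/poly.

We use two standard results.

* **Isolation [16].** A randomized polynomial-time algorithm maps a formula with $n$ variables to a circuit. If the formula is unsatisfiable, so is the circuit. Otherwise the circuit has exactly one satisfying input with probability at least $1/(8n)$.
* **Factoring [12].** A nonzero bivariate polynomial over a finite field $F$ can be factored deterministically in time polynomial in its degrees and $|F|$.

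*Proof.* We give a nondeterministic polynomial-time procedure that accepts every unsatisfiable circuit and accepts no circuit with exactly one satisfying input.

Let $C$ be a circuit of fan-in two with $n\ge1$ inputs and size $s\ge n$. Let $q$ be the least power of two that is at least $Ks^2$, where $K$ is a sufficiently large constant. In particular, $q\ge 8cn$.

Let $F$ be the field of order $Q=q^m$, identified $\mathbb F_2$-linearly with $\{0,1\}^{m\ell}=[q]^m$. Note that $Q$ is polynomial in $s$. For $x\in\{0,1\}^n$ put
$$p_x(X)=\sum_{i=1}^n x_iX^{i-1}\in F[X].$$

For fixed $u\in F$, each bit of $p_x(u)$ is a parity of bits of $x$. The condition "$C(x)=1$ and $z=p_x(u)$" therefore has a circuit of size $O(s\log q)$. For large $K$, the usual gate-by-gate encoding turns it into a $q$-formula $\psi_u$. Thus
$$(\psi_u,A)\text{ is positive}\iff p_x(u)\in A\text{ for some }x\text{ with }C(x)=1.\tag{1}$$

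The procedure has three steps.

**Step 1: pruning.** For each $u\in F$, start with $S_u=F$. While $|S_u|>Q/(4n)$, guess two $t$-element sets $A,B\subseteq S_u$ and an element $y\in A\setminus B$. Reject unless $f(\psi_u,A)=f(\psi_u,B)$. Otherwise delete $y$ from $S_u$.

A successful guess always exists. Indeed, $|S_u|/t>q^{m-d}/(4cn)\ge 2q^{m-d-1}$, so
$$\binom{|S_u|}{t}\ge\Big(\frac{|S_u|}{t}\Big)^t>2^{(m-d-1)t\ell+1}.$$
This exceeds the number of possible images, so two distinct $t$-element sets collide.

**Step 2: interpolation** (as in Sudan [14]). Put $D=\lfloor Q/(2n)\rfloor$. Find a nonzero $H\in F[X,Y]$ with $\deg_XH<Q/2$ and $\deg_YH\le D$ such that $H(u,y)=0$ for all $u\in F$ and $y\in S_u$.

This is a homogeneous linear system with at most $Q^2/(4n)$ equations and $(Q/2)(D+1)>Q^2/(4n)$ unknowns. Hence it has a nonzero solution.

**Step 3: checking.** Factor $H$, and list all $x\in\{0,1\}^n$ for which $Y-p_x(X)$ divides $H$. There are at most $D$ of them. Accept if and only if none satisfies $C$.

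The running time is polynomial. If $C$ is unsatisfiable, some computation completes Step 1, and that computation accepts.

Now suppose $C$ has exactly one satisfying input $x^*$. By (1), $(\psi_u,A)$ is positive exactly when $p_{x^*}(u)\in A$. Two sets with the same image therefore either both contain $p_{x^*}(u)$ or both omit it. So Step 1 never deletes $p_{x^*}(u)$.

On any computation that completes Step 1, the polynomial $H(X,p_{x^*}(X))$ thus vanishes on all of $F$. Its degree is less than $Q/2+(n-1)D<Q$, so it is zero. Hence $Y-p_{x^*}(X)$ divides $H$, and Step 3 rejects.

Finally, given a formula of length $N$, run isolation $8N(N+1)$ times independently. For a satisfiable formula, the probability that no resulting circuit has exactly one satisfying input is less than $2^{-N}$. By the union bound, one choice of random bits works for all satisfiable formulas of length $N$. Take it as advice.

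A formula is then unsatisfiable if and only if our procedure accepts all the resulting circuits. Hence coNP ⊆ NP/poly. ∎

## 3. Feedback Vertex Set: proof of Theorem 1

We construct a multigraph in which a double edge counts as a cycle. Subdividing every edge gives a simple graph with the same minimum feedback vertex set size, so the theorem also holds for simple graphs.

Fix integers $m\ge4$ and $w\ge1$. Put
$$U=[wq],\qquad W=[w],\qquad J=[mw^2q],\qquad t=|U||W||J|=mw^4q^2 .$$
Given $(\psi,A)$ with $|A|=t$, list $A$ in lexicographic order to obtain a bijection
$$\theta=(\theta_1,\dots,\theta_m):U\times W\times J\to A .$$

**Groups.** Create the following disjoint groups of vertices:

1. one group $\{\sigma_a:a\in U\}$;
2. one group $\{h_j:j\in J\}$;
3. for each $r\in[m]$, a group $\{\lambda_{r,b,i}:b\in W,\ i\in[q]\}$;
4. for each variable of $\psi$, a group of two vertices, one for each of its literals;
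5. for each clause of $\psi$, a group with one vertex for each literal occurrence.

Vertices of the first three kinds are *terminals*. Add a vertex $\rho$, joined by a single edge to every terminal.

**Conflicts.** Join each of the following pairs by a double edge:

* two distinct vertices in the same group;
* $\lambda_{r,b,i}$ and $\lambda_{r',b',i'}$, whenever $b\ne b'$;
* $\lambda_{r,b,i}$ and each literal vertex on the bits of $z_r$ that is false when $z_r=i$;
* an occurrence vertex and the vertex of the opposite literal.

A *selection* consists of one vertex from each group, with no two in conflict. Its terminals have the form
$$\sigma_{a^*},\quad h_{j^*},\quad \lambda_{1,b^*,i_1},\dots,\lambda_{m,b^*,i_m}.\tag{2}$$
By the definition of the conflicts, terminals of this form extend to a selection exactly when $\psi$ has a satisfying assignment with $z=(i_1,\dots,i_m)$.

**Rings.** For each $(r,a,b)\in[m]\times U\times W$, add a cycle $R_{r,a,b}$ on new vertices $v_0,\dots,v_q$. Attach it by the single edges

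* $\sigma_av_0$;
* $\lambda_{r,b,i}v_i$ for every $i\in[q]$;
* $h_jv_{\theta_r(a,b,j)}$ for every $j\in J$.

Call the resulting graph $G$, and set
$$k=(\text{number of rings})+\sum_{\text{groups }\Gamma}(|\Gamma|-1).$$

**Lemma 6.** $G$ has a feedback vertex set of size at most $k$ if and only if $(\psi,A)$ is positive.

*Proof.* A feedback vertex set contains a vertex of each ring and all but at most one vertex of each group. These vertex sets are disjoint. A solution of size at most $k$ must therefore keep $\rho$, keep exactly a selection from the groups, and delete exactly one vertex from each ring.

Fix a selection with terminals (2). Its literal and occurrence vertices become isolated. Its terminals together with $\rho$ induce a star. Each ring becomes a path after one deletion, and there are no edges between different rings. The remaining graph is therefore a forest exactly when each of these paths has at most one edge to the star.

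If $(a,b)\ne(a^*,b^*)$, the ring $R_{r,a,b}$ has at most two edges to the star. Deleting its neighbour of $h_{j^*}$ leaves at most one.

The ring $R_{r,a^*,b^*}$ has exactly three edges to the star, ending at
$$v_0,\qquad v_{i_r},\qquad v_{\theta_r(a^*,b^*,j^*)}.$$
The last two indices are nonzero. Hence one deletion can remove two of these edges if and only if $i_r=\theta_r(a^*,b^*,j^*)$.

So the selection extends to a solution exactly when $(i_1,\dots,i_m)=\theta(a^*,b^*,j^*)$. Since $\theta$ has image $A$, the lemma follows. ∎

*Proof of Theorem 1.* We may assume $\varepsilon<1/4$. There are $mw^2q$ rings, and the variable and clause groups contribute at most $3q$ to $k$. Since $m\ge4$,
$$q\le k\le 2mw^2q+(m+1)wq+3q\le 2mw^2q\,(1+1/w).$$
Thus $k^2\le4mt(1+1/w)^2$ and $\log k=\ell+O(1)$.

Choose the constants $m,w$ so large that
$$(1-4\varepsilon)(1+1/w)^2\,m<m-3 .$$
Applied to $(G,k)$, a compression of length $(\frac14-\varepsilon)k^2\log k$ then outputs at most $(m-3)t\ell$ bits for all large $q$. The construction takes time $q^{O(1)}$. By Lemma 6, Lemma 5 applies with $d=2$ and $c=mw^4$. ∎

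## 4. Proof of Theorem 2

As in the duality lower bounds of [4, 11], we combine a hypothetical kernel with known reduction rules. We use two results.

* **Degree reduction [10, Section 3].** In polynomial time one can either reject an FVS instance correctly or produce an equivalent loopless multigraph instance with maximum degree at most twice its parameter. Neither the parameter nor the number of vertices increases. This is Algorithm 1 of the arXiv version of [10], run until the degree condition holds instead of stopping when the graph is small.
* **Approximation [1, 2].** FVS has a deterministic polynomial-time 2-approximation.

Suppose a kernel as in Theorem 2 exists. Put $K=\lceil\kappa k\rceil$, and let $N=\Theta(k^{1+\delta})$, with $N\ge K$, be an integer bound on its number of vertices. By slightly increasing $\kappa$ and $\delta$ if necessary, we may take both rational.

Apply the kernel and then degree reduction. The resulting graph $G'$ has at most $N$ vertices and maximum degree at most $2K$, and its parameter is at most $K$.

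If this is a yes-instance, it has at most $M=2K^2+N$ edges, and the approximation algorithm returns a feedback vertex set $X$ with $|X|\le2K$. If either check fails, or degree reduction rejected, output a fixed string meaning "no".

Otherwise, encode the instance as follows. The numerical parameters, the set $X$ and the forest $G'-X$ take $O(N\log N)$ bits. Each remaining edge is specified by an end in $X$ and its other end, hence by an integer in $[2KN]$. Sort these integers, keeping repetitions, and record their successive differences, starting from zero. There are at most $M$ differences, and they sum to at most $2KN$.

Let $B$ be the least power of two that is at least $N/K$. Write a difference $g$ as $\lfloor g/B\rfloor$ in unary, then a stop bit, then $g\bmod B$ in $\log B$ bits. The total is at most
$$\frac{2KN}{B}+M(1+\log B)\le 2K^2+M\Big(2+\log\frac NK\Big).$$

Since $\delta<1$, the whole encoding has length at most $(2\kappa^2\delta+o(1))k^2\log k$. As $2\kappa^2\delta<1/4$, Theorem 1 gives coNP ⊆ NP/poly. ∎

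## 5. Out-branchings: proof of Theorem 3

Consider a digraph with root $\rho$ and at least two vertices, and a set $L$ of non-root vertices. A directed path from $\rho$ is *open* if none of its vertices, except possibly the last, lies in $L$. A vertex is *reached* if it ends an open path. Call $L$ *nonseparating* if every vertex is reached.

The leaves of a spanning out-tree form a nonseparating set. Conversely, if $L$ is nonseparating, delete all arcs with tail in $L$ and take a search tree from $\rho$. This tree is spanning and has every vertex of $L$ as a leaf. So LOB asks for a nonseparating set of size at least $k$.

### Construction

Take $m=6$ and $t=q^4$. Let $\mathcal P$ be the set of the $q^2$ nonvertical lines in the plane $\mathbb F_q^2$. Number the vertical lines $1,\dots,q$, and write $\operatorname{col}(\pi)$ for the number of the one through a point $\pi$.

Each line of $\mathcal P$ has one point in each column, and each point lies on $q$ lines of $\mathcal P$. Two distinct lines are disjoint if their slopes agree, and otherwise share exactly one point.

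Put $J=[q^2]$. Given $(\psi,A)$ with $|A|=t$, fix a bijection $\theta:\mathcal P\times J\to A$.

**The control formula.** We extend $\psi$ to a CNF formula $\Phi$, whose clauses may be long.

A *selector* over a domain $\Omega$ consists of variables $e_\omega$, for $\omega\in\Omega$, exactly one of which is true. A linear-size circuit checks this, so it can be enforced with $O(|\Omega|)$ variables and clauses. For any $T\subseteq\Omega$, the two clauses
$$\neg x\vee\bigvee_{\omega\in T}e_\omega,\qquad x\vee\bigvee_{\omega\notin T}e_\omega$$
make $x$ true exactly when the selected value lies in $T$. Hence a predicate of one selector, or a conjunction of two such predicates, costs $O(1)$ variables and clauses.

Add selectors for $P^*\in\mathcal P$, $j^*\in J$ and $i_1,\dots,i_6\in[q]$. Require $z_r=i_r$ bit by bit. The equation $\theta(P^*,j^*)=(i_1,\dots,i_6)$ is equivalent to twelve *tests*:
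$$\theta_r(P^*,j^*)\le i_r,\qquad q+1-\theta_r(P^*,j^*)\le q+1-i_r\qquad(r\in[6]).$$
Each has the form $\tau(P^*,j^*)\le g$, where $\tau:\mathcal P\times J\to[q]$ is a known table and $g\in[q]$ is determined by one selector. The digraph will enforce these tests.

For each test, add fresh variables called *gates*, with clauses forcing the following values. Here $P$ ranges over lines, $j$ over $J$, $\alpha$ over slopes and $\pi$ over points.

| Gate | True exactly when |
|---|---|
| $a_P$ | $P=P^*$ |
| $h_j$ | $j=j^*$ |
| $b_\alpha$ | $P^*$ has slope $\alpha$ |
| $y_\pi$ | $\pi\in P^*$ and $\operatorname{col}(\pi)>g$ |
| $y'_\pi$ | $\pi\in P^*$ and $\operatorname{col}(\pi)\le g$ |

The formula $\Phi$ has $O(q^2)$ variables and clauses. The pair $(\psi,A)$ is positive exactly when some satisfying assignment of $\Phi$ passes all twelve tests.

**The digraph.** Start with a root $\rho$. For each variable $x$ of $\Phi$, add literal vertices $x$ and $\bar x$, and a sink whose in-neighbours are these two vertices. For each clause, add a sink whose in-neighbours are its literals.

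We identify each gate with its positive literal vertex. Add an arc from $\rho$ to every literal vertex that is not a gate.

For each test, add a *hub* $\eta$ and a sink whose only in-neighbour is $\eta$. For each test and each $P\in\mathcal P$, add a *track*: a path $P[1],\dots,P[q+2]$ with arcs in both directions. Within each test, add the following arcs.

| Gate | Arcs from | Arcs to |
|---|---|---|
| $a_P$ | $\rho$ | $P[1]$ |
| $h_j$ | $\eta$, and $P[\tau(P,j)]$ for all $P$ | $\eta$ |
| $b_\alpha$ | $\eta$ | $P[1]$ and $P[q+2]$ for all $P$ of slope $\alpha$ |
| $y_\pi$ | $P[\operatorname{col}(\pi)+2]$ for all $P\ni\pi$ | $P[1]$ and $P[q+2]$ for all $P\ni\pi$ |
| $y'_\pi$ | $\eta$ | $P[1]$ and $P[q+2]$ for all $P\ni\pi$ |

Set
$$k=(\text{number of sinks})+(\text{number of variables of }\Phi)+2(\text{number of tracks})=\Theta(q^2).$$

### Correctness

**Lemma 7.** There is a nonseparating set of size at least $k$ if and only if $(\psi,A)$ is positive.

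*Proof.* Let $L$ be nonseparating. Because the sinks are reached, $L$ contains no hub and at most one literal of each variable.

A track can be entered only at its ends. If $L$ contained two nonconsecutive vertices of a track, the vertices between them would not be reached. So $L$ contains at most two vertices of each track.

Suppose $|L|\ge k$. Then all these bounds are attained: $L$ contains exactly one literal of each variable and exactly two consecutive vertices of each track. Declare the literals outside $L$ true. Since the clause sinks are reached, this assignment satisfies $\Phi$. Fix a test; we show that it is passed.

Let $\pi\in P^*$ lie in a column $i>g$, and take an open path to $y_\pi$. Its penultimate vertex is $P[i+2]$ for some line $P\ni\pi$.

Suppose $P\ne P^*$. The path must then have entered the track of $P$ from a true gate other than $y_\pi$. There is no such gate:

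* $a_P$ and $y'_\pi$ are false;
* the slope gate of $P$ is false, since $P$ meets $P^*$;
* both gates of every other point of $P$ are false, since that point is not on $P^*$.

Hence $P=P^*$, and $P^*[i+2]\notin L$. This holds for every $i>g$. The two vertices $P^*[e],P^*[e+1]$ in $L$ therefore satisfy $e\le g+1$.

Now take an open path to $h_{j^*}$. The gates, hub and tracks of this test can be entered from outside only by the arcs $\rho\to a_P$. The path therefore begins
$$\rho,\ a_{P^*},\ P^*[1],\dots,P^*[i]$$
for some $i<e$, and then moves to a gate. In particular $i\le g$.

That gate is true, since it is either internal to the path or equal to $h_{j^*}$. It cannot be a gate $y_\pi$, because its column would be $i-2\le g$. So it is $h_{j^*}$, and $\tau(P^*,j^*)=i\le g$. All tests are passed, so $(\psi,A)$ is positive.

Conversely, take a satisfying assignment of $\Phi$ that passes all tests. Let $L$ contain all sinks and all false literals. For each test, let it also contain $P^*[g+1]$ and $P^*[g+2]$, together with $P[1]$ and $P[2]$ for every $P\ne P^*$. Then $|L|=k$.

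Within each test, the vertices are reached in the following order.

1. All gates $a_P$ are reached from $\rho$. Through $a_{P^*}$ we reach $P^*[1],\dots,P^*[g+1]$.
2. Since $\tau(P^*,j^*)\le g$, we reach $h_{j^*}$ and then $\eta$. From $\eta$ we reach all gates $h_j$, $b_\alpha$ and $y'_\pi$.
3. Through the true slope gate we reach $P^*[q+2],\dots,P^*[g+2]$, and hence every true gate $y_\pi$.
4. Every line $P\ne P^*$ is parallel to $P^*$ or meets it. In either case, a true gate that is already reached points to both ends of its track. So we reach $P[1]$ and $P[q+2],\dots,P[2]$.
5. Every point $\pi$ lies on a line $P\ne P^*$, and $P[\operatorname{col}(\pi)+2]\notin L$. So we reach all remaining gates $y_\pi$.

All other literal vertices are reached directly from $\rho$. Every sink has a reached in-neighbour outside $L$. Hence $L$ is nonseparating. ∎

*Proof of Theorem 3.* The construction takes time $q^{O(1)}$, and $q^2\le k\le c_0q^2$ for an absolute constant $c_0$. Put $\gamma=1/(3c_0^2)$. For large $q$,
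$$\gamma k^2\log k\le \tfrac13q^4(2\ell+\log c_0)\le t\ell .$$
By Lemma 7, Lemma 5 applies with $c=1$, $d=4$ and $m=6$. ∎

## 6. What remains open

Assuming coNP ⊄ NP/poly, both linear-vertex questions have negative answers, and the optimal numbers of bits and edges are determined up to constant factors. The optimal number of vertices remains undetermined. For proper FVS kernels, its exponent lies between $9/8$ and $2$. Our proofs concern deterministic kernels and do not cover randomized kernels with constant error probability.

## References

1. V. Bafna, P. Berman, T. Fujito. A 2-approximation algorithm for the undirected feedback vertex set problem. *SIAM J. Discrete Math.*, 1999.
2. A. Becker, D. Geiger. Optimization of Pearl's method of conditioning and greedy-like approximation algorithms for the vertex feedback set problem. *Artificial Intelligence*, 1996.
3. M. Bonamy, Ł. Kowalik, M. Pilipczuk, A. Socała. Linear kernels for outbranching problems in sparse digraphs. arXiv:1509.01675.
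4. J. Chen, H. Fernau, I. Kanj, G. Xia. Parametric duality and kernelization: lower bounds and upper bounds on kernel size. *SIAM J. Comput.*, 2007.
5. J. Daligault, G. Gutin, E. J. Kim, A. Yeo. FPT algorithms and kernels for the directed $k$-leaf problem. arXiv:0810.4946.
6. J. Daligault, S. Thomassé. On finding directed trees with many leaves. arXiv:0904.2658.
7. H. Dell, D. van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. *J. ACM*, 2014.
8. L. Fortnow, R. Santhanam. Infeasibility of instance compression and succinct PCPs for NP. *J. Comput. Syst. Sci.*, 2011.
9. S. Fortune. A note on sparse complete sets. *SIAM J. Comput.*, 1979.
10. Y. Iwata. Linear-time kernelization for feedback vertex set. ICALP 2017; arXiv:1608.01463.
11. Ł. Kowalik, M. Mucha. A $9k$ kernel for nonseparating independent set in planar graphs. WG 2012.
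12. A. K. Lenstra. Factoring multivariate polynomials over finite fields. *J. Comput. Syst. Sci.*, 1985.
13. D. Sivakumar. On membership comparable sets. *J. Comput. Syst. Sci.*, 1999.
14. M. Sudan. Decoding of Reed Solomon codes beyond the error-correction bound. *J. Complexity*, 1997.
15. S. Thomassé. A $4k^2$ kernel for feedback vertex set. *ACM Trans. Algorithms*, 2010.
16. L. Valiant, V. Vazirani. NP is as easy as detecting unique solutions. *Theoret. Comput. Sci.*, 1986.
17. *A Polynomial Compression Lower Bound for Directed Feedback Vertex Set*, arXiv:2612.13108; *Directed Feedback Vertex Set has No Polynomial Kernel*, arXiv:2612.15451.
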